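\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Method}[Theorem]{The method of proof}

\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\qq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Complete intersection uniformization]{Complete intersection uniformization of extensions of valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An extension of valuation rings $V\subset V'$ need not be a filtered direct limit of smooth $V$-algebras. We show that $V'$ is always a filtered union of flat complete intersection $V$-subalgebras. No condition is imposed on the characteristic, the residue fields or the value groups, which completes results of Popescu and of Kato and Thatte. It follows that every valuation of an arithmetic scheme, or of an excellent Henselian local domain, is centered at a complete intersection point of some birational model. The Henselian case is obtained by mapping the completion to an ultrapower.
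\end{abstract}

\maketitle

\section{A complete intersection version of local uniformization}

By Zariski's local uniformization \cite{Zar}, a valuation ring containing $\bf Q$ is a filtered union of smooth $\bf Q$-algebras. Popescu \cite{Po2} studied the analogue for an extension of valuation rings $V\subset V'$, that is, for an injective local map. He showed that $V'$ is a filtered direct limit of smooth $V$-algebras if the extension is immediate and ${\bf Q}\subset V$, and that this can fail once the value group grows. In positive residue characteristic it can fail even for immediate extensions. This led to the problem whether the statement becomes true for all extensions when smooth algebras are replaced by complete intersections. Popescu obtained the following partial answers (see \cite[Theorems 3 and 5]{Po4}, and also \cite{Po3}).

\begin{Theorem}[Popescu]\label{pop}
Let $V\subset V'$ be an extension of valuation rings of residue characteristic $p\geq 0$, with value groups $\Gamma\subset\Gamma'$.
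\begin{enumerate}
\item If the extension is immediate, then $V'$ is a filtered union of complete intersection $V$-subalgebras.
\item If $V'$ is Henselian, the residue field extension is separable and, when $p>0$, the group $\Gamma'/\Gamma$ has no $p$-torsion, then $V'$ is a filtered direct limit of complete intersection $V$-algebras.
\end{enumerate}
\end{Theorem}

Kato and Thatte \cite[Theorem 6.2]{KT} proved the union statement for finite Galois extensions of Henselian valued fields, and based their ramification theory on it. Extensions of prime degree appear in \cite[Proposition 6.3.13]{GR} and in Gabber's appendix to \cite{KST}.

A ring map is \emph{syntomic} if it is flat and finitely presented, and its fibers are local complete intersections. A \emph{relative global complete intersection} over $A$ is an algebra $A[Y_1,\dots,Y_n]/(f_1,\dots,f_c)$ whose nonempty fibers have dimension $n-c$. Such an algebra is syntomic, and every syntomic algebra has this form Zariski locally \cite[00SW, 00SY]{SP}. Our main result solves the problem in general, in the stronger form with unions.

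\begin{Theorem}\label{main}
Let $V\subset V'$ be any extension of valuation rings. Then $V'$ is a filtered union of $V$-subalgebras which are relative global complete intersections.
\end{Theorem}

The proof follows from Proposition \ref{red}, Corollary \ref{free} and Proposition \ref{tors}. Since we get subalgebras, the theorem produces birational models.

\begin{Theorem}\label{unif}
Let $A$ be a Dedekind domain or an excellent Henselian local ring, $R$ a domain of finite type over $A$, and $V$ a valuation ring of $\Frac R$ containing $R$. Then there is a finitely generated $R$-subalgebra $B\subset V$ whose local ring at the center of $V$ is a complete intersection.
\end{Theorem}

We have in mind rings of mixed characteristic and rings of power series. In mixed characteristic, regular birational models are known up to dimension three \cite{CP}. In higher dimension one has Cohen--Macaulay birational models \cite{Kaw}, \cite{Ces}, and regular local models after an extension of the function field \cite{ILO}. Unlike Macaulayfication, Theorem \ref{unif} is local: we do not glue the models belonging to different valuations.

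\begin{Method}
We adapt two ideas of \cite{Po2} and of its Appendix by \v{C}esnavi\v{c}ius.

The first is to separate a monomial part, treated by Perron's algorithm, from the rest, treated by successive approximation. In \cite{Po2} the monomial part comes from a cross-section of the valuation. This is the solution of an infinite system of equations, found in a tower of ultrapowers. For Theorem \ref{main} a finite piece of a cross-section is enough, provided that we keep the equations which it satisfies. If $\Frac V'=K(x)$, we take finitely many elements $Q_i(x)$ and form the algebra $M$ spanned by the Laurent monomials of nonnegative value in indeterminates $Z_i$ standing for them. This algebra is a union of syntomic $V$-algebras (Proposition \ref{monomial}). We choose the $Q_i$, by a descending induction on the degree, so that the initial forms of their relations are a regular sequence (Lemmas \ref{tower} and \ref{height}). The relations then cut out a syntomic subalgebra of $V'$. The $Q_i$ are a rough form of the key polynomials of MacLane and Vaqui\'e \cite{Mac}, \cite{Vaq}, whose theory we do not need. The passage from initial forms to toric models follows an idea of Teissier \cite{Tei}.

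The second idea is to solve the infinite system in an ultrapower and to come back with finitely many equations. We need it for Theorem \ref{unif}. A model over the completion $\hat A$ can be approximated by models over $A$, but the given valuation has no reason to have a center on them. We first map $\hat A$ to an ultrapower of $A$, and uniformize the valuation induced on $\hat A$ by the ultrapower of $V$. Then almost all the resulting approximations carry a center of $V$.
\end{Method}

\section{A reduction to the case of simple extensions}

In Sections 2--5, $V\subset V'$ is an extension of valuation rings. We write $K\subset K'$ for the fraction fields, $\mm$, $\mm'$ for the maximal ideals, $k\subset k'$ for the residue fields, $\Gamma\subset\Gamma'$ for the value groups and $\val$ for the valuation.

Given rings $A\subset B$, we call $B$ a \emph{syntomic union} over $A$ if every finite subset of $B$ lies in a syntomic $A$-subalgebra. These subalgebras are finitely generated, so they then form a filtered family. A filtered union of syntomic unions over $A$ is again one. So is any nonzero localization of a syntomic union which is a domain.

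\begin{Lemma}\label{trans}
Let $B$ be a filtered union of subrings $B_i$, and let $B\subset C$ be syntomic. Then $C$ is a filtered union of subrings $C_i$, defined for large $i$, with $B_i\subset C_i$ syntomic. In particular, if $B$ is a syntomic union over $A$ and $D$ is a syntomic union over $B$, then $D$ is a syntomic union over $A$.
\end{Lemma}

\begin{proof}
By \cite[0C33]{SP} we have $C=C_j\otimes_{B_j}B$ for some $j$ and some syntomic $B_j$-algebra $C_j$. For $i\geq j$ put $C_i=C_j\otimes_{B_j}B_i$. The map $C_i\to C$ is injective because $C_j$ is flat over $B_j$, and $C$ is the union of the $C_i$. The last assertion follows because syntomic maps are stable under composition.
\end{proof}

\begin{Lemma}\label{slice}
Let $C$ be a syntomic $V$-algebra and $\nn\subset C$ a prime over $\mm$. Let $e_1,\dots,e_s\in\nn$ generate an ideal of height $s$ in $(C/\mm C)_\nn$. Then $(C/(e_1,\dots,e_s))_c$ is syntomic over $V$ for some $c\in C\setminus\nn$.
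\end{Lemma}

\begin{proof}
After inverting an element outside $\nn$, we may assume that $C$ is a relative global complete intersection, given by $d$ equations in $n$ variables. The quotient is given by $d+s$ equations, and its closed fiber has dimension $n-d-s$ at $\nn$. Apply \cite[00ST, 00SW]{SP}.
\end{proof}

\begin{Proposition}\label{red}
For Theorem \ref{main}, it suffices to show that $V'$ is a syntomic union over $V$ in the following two cases:
\begin{enumerate}
\item[(a)] $K'=K(x)$ and $\val(x)$ has infinite order in $\Gamma'/\Gamma$;
\item[(b)] $K'=K(x)$ and $\Gamma'/\Gamma$ is a torsion group.
\end{enumerate}
\end{Proposition}

\begin{proof}
A syntomic subalgebra of $V'$ becomes a relative global complete intersection after we invert one of its elements outside $\mm'$, and it then still lies in $V'$. So we must show that $V'$ is always a syntomic union over $V$.

The ring $V'$ is the filtered union of the valuation rings $V'\cap K(x_1,\dots,x_n)$. By Lemma \ref{trans} we may assume that $K'=K(x)$. If (b) does not hold, choose $y\in K'$ whose value has infinite order modulo $\Gamma$. Then $y$ is transcendental over $K$, so $K'$ is a finite simple extension of $K(y)$. Thus $V\subset V'\cap K(y)$ falls under (a) and $V'\cap K(y)\subset V'$ falls under (b). We conclude by Lemma \ref{trans}.
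\end{proof}

\section{Structure of monomial algebras over valuation rings}

We use the following form of Perron's algorithm (see \cite[6.1.30]{GR} or \cite[Lemma A.9]{Po2}).

\begin{Lemma}\label{perron}
Finitely many nonnegative elements of a totally ordered abelian group lie in a monoid generated by finitely many positive, ${\bf Z}$-linearly independent elements.
\end{Lemma}

Used directly, this lemma gives algebras which need not be flat over $V$. We need a relative version. Its case distinction is similar to those in \cite[6.3.13]{GR} and \cite[Sections 1, 2]{Po4}.

\begin{Lemma}\label{monoid}
Let $G\subsetneq G'$ be finitely generated totally ordered abelian groups. There is a group $H$ with $G\subsetneq H\subset G'$ such that every finite subset of $H_{\geq0}$ lies in a monoid of one of the following kinds, where $u,u'\in H_{>0}$:
\begin{enumerate}
\item $G_{\geq0}+{\bf N}u$, where the class of $u$ generates the group $H/G$;
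\item $G_{\geq0}+{\bf N}u+{\bf N}u'$, where $H/G\cong{\bf Z}$ and the classes of $u$, $u'$ are $b$, $-a$ for coprime positive integers $a$, $b$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The convex subgroups of $G'$ form a finite chain. Let $\Delta$ be the smallest one not contained in $G$, and let $\Delta_0\subset G$ be its predecessor. Choose $\delta\in\Delta\setminus G$ and put $H=G+{\bf Z}\delta$. We view the archimedean groups
\[
E=(G\cap\Delta)/\Delta_0\ \subset\ D=(H\cap\Delta)/\Delta_0
\]
as subgroups of $\bf R$, and denote images in $D$ by a bar. Note that $D/E\cong H/G$.

Let $S\subset H_{\geq 0}$ be finite. We may discard its elements lying in $G$. Put $S_1=S\cap\Delta$ and $S_2=S\setminus\Delta$. Then $\bar y>0$ for $y\in S_1$, and the elements of $S_2$ exceed all of $\Delta$. We make two observations about positive elements $u,u'\in(H\cap\Delta)\setminus\Delta_0$. Both also apply to a single element $u$.

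(i) If the classes of $u,u'$ generate $H/G$ as a monoid, then $S_2$ lies in $G_{\geq0}+{\bf N}u+{\bf N}u'$. Indeed, for $y\in S_2$ some $y-ju-j'u'$ with $j,j'\in{\bf N}$ lies in $G$, and it is positive.

(ii) Suppose that $\bar y\in{\bf N}\bar u+{\bf N}\bar u'$ for all $y\in S_1$. Then $S_1\subset G_{\geq0}+{\bf N}u+{\bf N}u'$ after we subtract from $u$ and $u'$ a suitable element of $\Delta_0$. Indeed, $y-ju-j'u'\in\Delta_0$ for some $(j,j')\in{\bf N}^2\setminus\{0\}$, and we subtract the largest of the absolute values of these differences.

{\bf First assume} that $E$ is dense in $\bf R$. Then every class in $D/E$ contains arbitrarily small positive numbers. If $H/G$ is finite of order $e$, take $u$ in a generating class with $0<e\bar u<\bar y$ for all $y\in S_1$. For such $y$ some $y-ju$ with $0\leq j<e$ lies in $G$ and has positive image in $D$. With (i) this gives a monoid of kind (1). If $H/G\cong{\bf Z}$, take $u,u'$ in the classes $1,-1$ with $\bar u,\bar u'$ positive and small enough. In the same way we get a monoid of kind (2).

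{\bf Next assume} that $D$ is cyclic. Let $u$ lift its positive generator and adjust it by (ii). If $H/G$ is finite, (i) gives kind (1). Otherwise write each $y\in S_2$ as $g_y+j_yu$ with $g_y\in G$ and $j_y\in\bf Z$. The $g_y$ exceed $\Delta$. If no $j_y$ is negative, we have kind (1). If some $j_y$ is negative, put $a=\max(-j_y)$, $g=\min g_y$ and $u'=g-au>0$. Then
\[
y=(g_y-g)+(a+j_y)u+u',
\]
so we have kind (2) with $b=1$.

{\bf In the remaining case} $E\cong{\bf Z}$, $D\cong{\bf Z}^2$ and $D/E\cong{\bf Z}$. Apply Lemma \ref{perron} to the $\bar y$ with $y\in S_1$, the positive generator of $E$, and positive elements of $D$ in the classes $1$ and $-1$. These elements generate $D$. So we get a positive basis $\bar u,\bar u'$ of $D$ such that they all lie in ${\bf N}\bar u+{\bf N}\bar u'$. The classes of $\bar u,\bar u'$ generate $\bf Z$ as a monoid, so they are coprime and of opposite signs. Now (i) and (ii) give kind (2).
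\end{proof}

Let $\gamma_1,\dots,\gamma_r\in\Gamma'$ and let $Z=(Z_1,\dots,Z_r)$ be indeterminates. A \emph{monomial} is an element $cZ^\alpha$ with $c\in K^*$ and $\alpha\in{\bf Z}^r$. Its \emph{weight} is $\val(c)+\sum\alpha_i\gamma_i$. Let $M\subset K[Z^{\pm1}]$ be the $V$-algebra spanned by the monomials of nonnegative weight.

Choose a basis of the lattice $\{\alpha:\sum\alpha_i\gamma_i\in\Gamma\}$, and monomials $T=(T_j)$ of weight zero having these exponents. The monomials whose weight is in $\Gamma_{\geq0}$ span the Laurent polynomial ring $V[T^{\pm1}]$.

\begin{Proposition}\label{monomial}
The algebra $M$ is a syntomic union over $V$.
\end{Proposition}

\begin{proof}
Fix finitely many monomials in $M$. Let $G'$ be the group generated by their weights and by the $\gamma_i$. Every element of $G'$ is the weight of a monomial. For a group $G$ between $G'\cap\Gamma$ and $G'$, let $M_G$ be the $V$-algebra spanned by the monomials with weight in $G_{\geq0}$. Then $M_{G'\cap\Gamma}=V[T^{\pm1}]$ is smooth, and $M_{G'}$ contains the given monomials. Ascending chains of subgroups of $G'$ are finite. So by Lemma \ref{trans} it suffices to show that $M_H$ is a syntomic union over $M_G$, where $G\subsetneq H$ are as in Lemma \ref{monoid}.

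Take finitely many monomials with weights in $H_{\geq0}$. Let $u$, or $u$ and $u'$, be given by Lemma \ref{monoid} for these weights, and let $U$, $U'$ be monomials of weights $u$, $u'$. Our monomials lie in $M_G[U]$, respectively in $M_G[U,U']$.

The weight modulo $\Gamma+G$ grades $K[Z^{\pm1}]$ by $(\Gamma+G')/(\Gamma+G)\cong G'/G$, and $M_G$ lies in degree zero. Hence monomials of distinct degrees are linearly independent over $M_G$. In kind (1) it follows that $M_G[U]$ is a polynomial ring if $H/G$ is infinite. If $H/G$ has order $e$, it is defined by the single equation $U^e=h$, where $h\in M_G$. In kind (2) the monomial $h=U^aU'^b$ lies in $M_G$, and the monomials $U^jU'^{j'}$ with $j<a$ or $j'<b$ have pairwise distinct degrees. So $M_G[U,U']$ is defined by the single equation $U^aU'^b=h$. In each case the algebra is a free $M_G$-module, and its fibers are affine lines or hypersurfaces. Thus it is syntomic.
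\end{proof}

\begin{Corollary}\label{free}
In case {\upshape(a)} of Proposition \ref{red}, $V'$ is a syntomic union over $V$.
\end{Corollary}

\begin{proof}
Take $r=1$ and $\gamma_1=\val(x)$, and identify $Z_1$ with $x$. The nonzero terms of a polynomial in $x$ have distinct values. Given $f(x)/g(x)\in V'$, divide $f$ and $g$ by the term of $g$ of least value. Both quotients lie in $M$, and the second is a unit of $V'$. So $V'$ is a localization of $M$.
\end{proof}

\section{Simple extensions with torsion value group extension}

In this section $K'=K(x)\neq K$ and $\Gamma'/\Gamma$ is a torsion group. Let $\mathcal P$ be the set of nonzero polynomials in $K[X]$ of degree less than $[K':K]\leq\infty$. For $f\in\mathcal P$ put $w(f)=\val(f(x))$.

A sequence $Q=(Q_1,\dots,Q_r)$ in $\mathcal P$ defines weights $\gamma_i=w(Q_i)$. For a nonzero $F\in K[Z]$, let $\wt(F)$ be the least weight of its monomials. With $q=(Q_1(x),\dots,Q_r(x))$ we have $\wt(F)\leq\val(F(q))$. We use the following terms.
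\begin{enumerate}
\item $F$ is \emph{exact} if $\wt(F)=\val(F(q))$.
\item A nonzero $F\in K[Z_1,\dots,Z_i]$ is \emph{distinguished in $Z_i$} if, as a polynomial in $Z_i$, all its nonzero coefficients are exact.
\item $F$ is an \emph{expression} of $f\in K[X]$ if $F(Q)=f$.
\item $Q$ is a \emph{tower} if $\deg Q_1=1$ and, for each $i<r$, the polynomial $Q_{i+1}$ has an expression $R_i\in K[Z_1,\dots,Z_i]$ which is distinguished in $Z_i$ and is not exact.
\end{enumerate}

\begin{Lemma}\label{tower}
Let $1\leq N<[K':K]$. Let $\mathcal F\subset\mathcal P$ be a finite set of polynomials of degree at most $N$, and let $P\in K[X]$ be any nonzero polynomial. There is a tower $(Q_1,\dots,Q_r)$ of polynomials of degree at most $N$ such that every element of $\mathcal F$ has an exact expression and $P$ has an expression distinguished in $Z_r$.
\end{Lemma}

\begin{proof}
Say that $f\in\mathcal P$ is \emph{computed by} a finite set $\mathcal G\subset\mathcal P$ if $f$ is a sum of products $cg_1\cdots g_m$, with $c\in K^*$, $m\geq0$ and $g_j\in\mathcal G$, such that each product has value at least $w(f)$. Thus $f$ has an exact expression if and only if it is computed by $\{Q_1,\dots,Q_r\}$. If $f$ is computed by $\mathcal G$ and all elements of $\mathcal G$ have exact expressions, then substitution gives an exact expression of $f$.

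We use induction on $N$. We may assume that the elements of $\mathcal F$ are monic and that one of them has degree $N$. Among those of degree $N$, choose $g$ with $w(g)$ maximal. If $f\neq g$ is another one, then $f=g+(f-g)$ and both summands have value at least $w(f)$. So we may replace $f$ by $f-g$. Hence we may assume that $\mathcal F=\{g\}\cup\mathcal F'$, where the elements of $\mathcal F'$ have degree less than $N$.

If $N=1$, the tower $(g)$ works, because nonzero constants are exact. Let $N>1$. If $g$ is computed by a finite set $\mathcal G$ of polynomials of degree less than $N$, we apply the induction hypothesis to $\mathcal F'\cup\mathcal G$ and $P$.

Otherwise write $P=\sum_jp_jg^j$ with $\deg p_j<N$. Apply the induction hypothesis to the set consisting of $\mathcal F'$ and the nonzero $p_j$, with $g$ in the role of $P$. We get a tower $(Q_1,\dots,Q_r)$ of polynomials of degree less than $N$, and an expression $R_r$ of $g$ distinguished in $Z_r$. It is not exact, since $g$ is not computed by polynomials of smaller degree. So $(Q_1,\dots,Q_r,g)$ is a tower. For this tower $g$ has the exact expression $Z_{r+1}$, and the elements of $\mathcal F'$ keep their exact expressions. If $F_j\in K[Z_1,\dots,Z_r]$ is an exact expression of $p_j\neq0$, then $\sum F_jZ_{r+1}^j$ is an expression of $P$ distinguished in $Z_{r+1}$.
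\end{proof}

Fix a tower $Q$ and put $E_i=R_i-Z_{i+1}$ for $i<r$. If $x$ is transcendental, put $s=r-1$. If $x$ is algebraic, put $s=r$ and assume given an expression $E_r=R_r$ of its minimal polynomial which is distinguished in $Z_r$. The substitution $Z\mapsto Q$ identifies $K[Z]/(E_1,\dots,E_{r-1})$ with $K[X]$. Therefore in both cases
\begin{equation}\label{gen}
K[Z^{\pm1}]/(E_1,\dots,E_s)\longrightarrow K',\quad Z\mapsto q,\quad\text{is injective.}
\end{equation}

Let $M$ be the monomial algebra for the weights $\gamma_i$, and let $\theta\colon M\to V'$ be given by $Z\mapsto q$. For $i\leq s$ choose a monomial $h_i$ of $R_i$ of least weight. For $i<r$ we have $\wt(R_i)<\gamma_{i+1}$, since $R_i$ is not exact. So the elements $e_i=E_i/h_i$, $i\leq s$, lie in $M$ and in the kernel of $\theta$.

\begin{Lemma}\label{height}
Let $C$ be a finitely generated $V$-subalgebra of $M$ containing $V[T^{\pm1}]$ and $e_1,\dots,e_s$. Put $\nn=C\cap\theta^{-1}(\mm')$. Then $e_1,\dots,e_s$ generate an ideal of height $s$ in $(C/\mm C)_\nn$.
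\end{Lemma}

\begin{proof}
Every monomial has a power with weight in $\Gamma$. Hence $M$ is integral over $V[T^{\pm1}]$, and the monomials of positive weight are nilpotent modulo $\mm M$. The quotient of $M$ by these monomials is $\bar M=k[T^{\pm1}]$. Consider the maps
\[
\Spec\bar M\longrightarrow\Spec C/\mm C\longrightarrow\Spec k[T^{\pm1}].
\]
The first is surjective by lying over, and the composite is the identity. So both are homeomorphisms. It thus suffices to compute the height in $\bar M_\xi$, where $\xi$ is the prime corresponding to $\nn$.

The substitution $Z_i\mapsto q_iZ_i$ sends $M$ into $V'[Z^{\pm1}]$. Reducing modulo $\mm'$ we get a map $\rho\colon\bar M\to k'[Z^{\pm1}]$. It sends the $T_j$ to nonzero multiples of monomials with independent exponents, so it is flat. The point ${\bf 1}=(1,\dots,1)$ lies over $\xi$.

For a nonzero $F\in K[Z]$ put $\ini(F)=\rho(F/h)$, where $h$ is a monomial of $F$ of least weight. This is well defined up to a unit, and $F$ is exact if and only if $\ini(F)({\bf 1})\neq0$. We have $\rho(e_i)=\ini(R_i)$. This Laurent polynomial involves only $Z_1,\dots,Z_i$ and vanishes at $\bf 1$.

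Write $R_i=\sum_jF_jZ_i^j$. Up to a unit, $\ini(R_i)$ is the sum of the terms $\mu_j\ini(F_j)Z_i^j$ over those $j$ for which $\wt(F_jZ_i^j)$ is least, where the $\mu_j$ are units of $k'[Z_1^{\pm1},\dots,Z_{i-1}^{\pm1}]$. The nonzero $F_j$ are exact. Hence $\ini(R_i)(1,\dots,1,Z_i)$ is not the zero polynomial. By induction on $i$, the point $(1,\dots,1)$ is isolated in the common zero locus of $\ini(R_1),\dots,\ini(R_i)$ in the torus with coordinates $Z_1,\dots,Z_i$.

So the $\rho(e_i)$ generate an ideal of height $s$ in the regular local ring of $k'[Z^{\pm1}]$ at $\bf 1$, and they form a regular sequence there. By faithful flatness, $e_1,\dots,e_s$ is a regular sequence in $\bar M_\xi$.
\end{proof}

\begin{Proposition}\label{tors}
In case {\upshape(b)} of Proposition \ref{red}, $V'$ is a syntomic union over $V$.
\end{Proposition}

\begin{proof}
We may assume that $K'\neq K$. Take finitely many nonzero elements $y_l=f_l(x)/g_l(x)$ of $V'$, with $f_l,g_l\in\mathcal P$. Apply Lemma \ref{tower} to the $f_l$ and $g_l$. For $P$ take the minimal polynomial of $x$ if $x$ is algebraic, and $1$ otherwise. We get a tower, to which the notation above applies, and exact expressions $F_l$, $G_l$ of $f_l$, $g_l$.

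Let $a_l$, $b_l$ be monomials of $F_l$, $G_l$ of least weight. Then $a_l/b_l$ has weight $\val(y_l)\geq0$. So $a_l/b_l$, $F_l/a_l$ and $G_l/b_l$ lie in $M$. The element $\theta(G_l/b_l)$ is a unit of $V'$, and
\begin{equation}\label{yl}
y_l=\theta(a_l/b_l)\,\theta(F_l/a_l)\,\theta(G_l/b_l)^{-1}.
\end{equation}

By Proposition \ref{monomial} there is a syntomic $V$-subalgebra $C\subset M$ containing these elements of $M$, the $e_i$, the $T_j^{\pm1}$, and a nonzero $K$-multiple of each $Z_i$. A power of $Z_i$ is a unit in $K[T^{\pm1}]$, so $C\otimes_VK=K[Z^{\pm1}]$. By Lemmas \ref{height} and \ref{slice}, the algebra $B=(C/(e_1,\dots,e_s))_c$ is syntomic over $V$ for some $c\notin\nn$. We may assume that $c$ is divisible by all the $G_l/b_l$.

The map $\theta$ induces a map $B\to V'$, whose image contains the $y_l$ by \eqref{yl}. Being flat over $V$, the ring $B$ embeds in $B\otimes_VK$. The latter is a localization of the ring in \eqref{gen}, so it embeds in $K'$. Hence $B\to V'$ is injective.
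\end{proof}

\begin{Remark}
Suppose that $V\subset V'$ is immediate and that $x$ is a pseudo-limit of a pseudo-convergent sequence $(v_i)$ in $K$ of transcendental type. Then the towers $(X-v_i)$ of length one suffice, and we recover localizations of the polynomial algebras used in \cite[Section 3]{Po2}. Longer towers take care of ramification, of residue field extensions and of sequences of algebraic type, all at once.
\end{Remark}

\section{Extensions of valuation rings}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Proposition \ref{red}, Corollary \ref{free} and Proposition \ref{tors}.
\end{proof}

The next corollary extends \cite[Theorem 6.2]{KT} to extensions which are not Galois, or not separable.

\begin{Corollary}
Suppose that $V$ is Henselian and $K'/K$ is finite. Then $V'$ is a filtered union of complete intersection $V$-subalgebras which are finite free $V$-modules.
\end{Corollary}

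\begin{proof}
Here $V'$ is integral over $V$. So its syntomic subalgebras are finite and flat over the local ring $V$, hence free.
\end{proof}

We also get a local form of the flattening theorem of Raynaud and Gruson \cite{RG}, with ``syntomic'' in place of ``flat''.

\begin{Corollary}
Let $A\subset R$ be domains with $R$ of finite type over $A$. There are finitely many pairs $(A_j,R_j)$ such that
\begin{enumerate}
\item $A_j$ is a finitely generated $A$-subalgebra of $\Frac A$;
\item $R\subset R_j\subset\Frac R$, and $R_j$ is a syntomic $A_j$-algebra;
\item every valuation ring of $\Frac R$ containing $R$ contains some $R_j$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Let $V'$ be such a valuation ring and put $V=V'\cap\Frac A$. By Theorem \ref{main}, $R$ lies in a syntomic $V$-subalgebra of $V'$. Apply Lemma \ref{trans} to the finitely generated $A$-subalgebras of $V$. We get a pair satisfying (1) and (2) with $R_j\subset V'$. Since $R_j$ is finitely generated over $R$, the valuation rings containing it form an open subset of the Zariski--Riemann space of $\Frac R$ over $R$. This space is quasi-compact.
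\end{proof}

\begin{Remark}
Andr\'e--Quillen homology commutes with filtered direct limits. So Theorem \ref{main} gives $H_i(V,V',-)=0$ for $i\geq2$. This vanishing is due to Gabber and Ramero \cite[Section 6.5]{GR} (see also \cite{Mae}), and it was not used above.
\end{Remark}

\section{The case when the base is a complete local ring}

We use the following standard facts on Noetherian local complete intersections (see \cite{Av} and \cite[19.3]{EGA}).
\begin{itemize}
\item They are stable under localization.
\item The target of a flat local map is a complete intersection if and only if the source and the closed fiber are.
\item If $t$ is a regular sequence in the maximal ideal of $D$, then $D$ is a complete intersection if and only if $D/(t)$ is.
\item The complete intersection locus of a quotient of a regular ring is open.
\end{itemize}

Let $A$ be a Noetherian domain and $V\supset A$ a valuation ring. We call $V$ \emph{uniformizable over $A$} if every finite subset of $V$ lies in a finitely generated $A$-subalgebra of $V$ whose local ring at the center of $V$ is a complete intersection. These local rings then form a filtered family with union $V$. We say that $A$ \emph{has property} $(*)$ if every valuation ring of $\Frac A$ containing $A$ is uniformizable over $A$. Fields and Dedekind domains have $(*)$, because these valuation rings are their localizations.

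\begin{Lemma}\label{up}
Let $A$ be a Noetherian domain.
\begin{enumerate}
\item If $A$ has $(*)$, then every valuation ring $V'\supset A$ is uniformizable over $A$. In particular, every domain $R\supset A$ of finite type over $A$ has $(*)$.
\item If $A$ is local, it suffices to check $(*)$ for valuation rings dominating $A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The ring $V=V'\cap\Frac A$ is a filtered union of local complete intersections $B_i$ essentially of finite type over $A$. A finite subset of $V'$ lies in a syntomic $V$-subalgebra by Theorem \ref{main}. So it lies in a syntomic $B_i$-subalgebra $C_i$ by Lemma \ref{trans}. The local ring of $C_i$ at the center of $V'$ is a complete intersection, and it is essentially of finite type over $A$. For the second assertion, add generators of $R$ to the finite subset.

(2) Let $V\supset A$ be a valuation ring of $\Frac A$. Choose a valuation ring of its residue field which dominates the image of $A$. Its preimage in $V$ is a valuation ring dominating $A$, and $V$ is a localization of it. Uniformizability passes to localizations.
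\end{proof}

The use of Weierstrass preparation below follows Gabber's algebraization method \cite{ILO}.

\begin{Proposition}\label{complete}
Every complete Noetherian local domain has $(*)$.
\end{Proposition}

\begin{proof}
By Cohen's theorem and Lemma \ref{up}(1), we may assume that $A=\Lambda[[x_1,\dots,x_d]]$, where $\Lambda$ is a field or a complete discrete valuation ring. We use induction on $d$, the case $d=0$ being clear.

Let $V$ be a valuation ring of $\Frac A$ dominating $A$, and take finitely many nonzero elements $f_l/g_l\in V$ with $f_l,g_l\in A$. Put $P=\Lambda[[x_1,\dots,x_{d-1}]][x_d]$. After a change of the variables, Weierstrass preparation shows that each $f_l$ and $g_l$ is the product of a unit of $A$ and an element of $P$. (If $\Lambda$ is not a field, first factor out a power of its uniformizer.) So we may assume that $f_l,g_l\in P$.

The ring $P$ has $(*)$ by the induction hypothesis and Lemma \ref{up}(1). Hence the $f_l/g_l$ lie in a finitely generated $P$-subalgebra $B\subset V\cap\Frac P$ which is a complete intersection at the center $\nn$ of $V$. Since $A$ is flat over $P$, the ring $B\otimes_PA$ embeds in $\Frac A$, and it lies in $V$. Its local ring at the center of $V$ is flat over $B_\nn$. The closed fiber is a field, because the maximal ideal $\nn\cap P$ of $P$ generates the maximal ideal of $A$ and has the same residue field. So this local ring is a complete intersection.
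\end{proof}

\section{The case when the base is not complete}

Now let $(A,\mm)$ be an excellent Henselian local domain with completion $\hat A$. By General N\'eron desingularization \cite{Po1}, $\hat A$ is a filtered direct limit of smooth $A$-algebras, and every finite system of polynomial equations over $A$ which is solvable in $\hat A$ is solvable in $A$. The following consequence is well known (compare \cite{BDLD}).

\begin{Lemma}\label{ultra}
There are an ultrapower $A^*$ of $A$ and an injective local $A$-algebra map $\sigma\colon\hat A\to A^*$.
\end{Lemma}

\begin{proof}
By \cite[Proposition A.6]{Po2}, for every infinite cardinal $\kappa$ there is an ultrapower $A^*$ with the following property: a system of at most $\kappa$ polynomial equations is solvable in $A^*$ whenever its finite subsystems are. Take $\kappa\geq\#\hat A$ and consider the system
\[
X_{a+b}=X_a+X_b,\quad X_{ab}=X_aX_b\quad(a,b\in\hat A),\qquad X_a=a\quad(a\in A).
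\]
It is solvable in $\hat A$, so its finite subsystems are solvable in $A$. A solution in $A^*$ is an $A$-algebra map $\sigma$. For each $N$, the induced map $\hat A/\mm^N\hat A=A/\mm^N\to A^*/\mm^NA^*$ is injective. Hence $\sigma$ is injective. It is local because $\mm A^*$ is the maximal ideal of $A^*$.
\end{proof}

We also need the stability of exactness under small perturbations (see \cite{Eis} or \cite[Lemma 3.1]{CdJ}).

\begin{Lemma}\label{perturb}
Let $D$ be a Noetherian ring, $\fa$ an ideal in its Jacobson radical, and $L_2\to L_1\to L_0$ an exact sequence of finite free $D$-modules. There is an $N$ such that every complex with the same terms, whose maps agree with the given ones modulo $\fa^N$, is exact.
\end{Lemma}

\begin{Proposition}\label{hensel}
Every excellent Henselian local domain $A$ has $(*)$.
\end{Proposition}

\begin{proof}
Let $V$ be a valuation ring of $\Frac A$ dominating $A$. Take elements $y_l=a_l/b_l$ of $V$, $1\leq l\leq n$, with $a_l,b_l\in A$.

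{\bf A model over the completion.} Let $\sigma$ be as in Lemma \ref{ultra}, and let $V^*$ be the ultrapower of $V$ for the same ultrafilter. Through $\sigma$, the ring $\hat A$ is a domain, and $\hat V=V^*\cap\Frac\hat A$ is a valuation ring dominating it. By Proposition \ref{complete} and the openness of the complete intersection locus, there is a subalgebra
\[
B=\hat A[z_1,\dots,z_m]\subset\hat V,\qquad z_l=y_l\ \text{ for } l\leq n,
\]
all of whose local rings are complete intersections. Write $z_j=f_j/g$ with $f_j,g\in\hat A$ and $g\neq0$. Write $B=\hat A[Z]/I$, and choose an exact sequence
\begin{equation}\label{cx}
\hat A[Z]^b\longrightarrow\hat A[Z]^a\longrightarrow\hat A[Z]
\end{equation}
whose last map has image $I$. The ideal $I$ contains the $gZ_j-f_j$ and the $b_lZ_l-a_l$, and a power of $g$ multiplies it into $(gZ_j-f_j)_j$.

These data involve finitely many elements of $\hat A$ and finitely many equations between them. So they descend along some map $\tau\colon A_1\to\hat A$ with $A_1$ smooth over $A$. We obtain elements $f_j,g\in A_1$, a complex over $A_1[Z]$ with base change \eqref{cx}, and its cokernel $B_1$. They satisfy
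\[
B_1\otimes_{A_1}\hat A=B,\qquad B_1[1/g]=A_1[1/g],\qquad b_lZ_l=a_l\ \text{ in } B_1.
\]
Moreover $\Tor_1^{A_1}(B_1,\hat A)=0$. Indeed, by enlarging its left term, the descended complex becomes the start of a free resolution of $B_1$. So this module is a quotient of the homology of \eqref{cx}.

{\bf Nearby models.} For an $A$-algebra map $\tau'\colon A_1\to A$ put $B'=B_1\otimes_{A_1,\tau'}A$. We claim that there is an $N\geq1$ with the following property. If $\tau'\equiv\tau$ modulo $\mm^N$, then at every prime over $\mm$ the local ring of $B'$ is a complete intersection, and $\tau'(g)$ is a nonzerodivisor in it.

The maps $\tau$ and $\tau'$ define retractions of the smooth $\hat A$-algebra $A_1\otimes_A\hat A$ onto $\hat A$, which we denote by the same letters. Let $D$ be the localization of this algebra at $\tau^{-1}(\mm\hat A)$. The kernel of $\tau\colon D\to\hat A$ is generated by a regular sequence $t=(t_i)$. The kernel of $\tau'\colon D\to\hat A$ is generated by the elements $t_i'=t_i-\tau'(t_i)$, as one checks modulo $\mm$ using Nakayama's lemma. Here $\tau'(t_i)\in\mm^N\hat A$.

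Put $B_2=B_1\otimes_{A_1}D$. Then $B_2/(t)=B$ and $B_2/(t')=B'\otimes_A\hat A$. As $D$ is flat over $A_1$, the Koszul homology satisfies
\[
H_1(t;B_2)=\Tor_1^{A_1}(B_1,\hat A)=0.
\]
Since $g$ is a nonzerodivisor in $B$, also $H_1(t,g;B_2)=0$.

Let $\fa=(\mm,t)B_2=(\mm,t')B_2$. At a prime $\qq\supset\fa$ the sequence $t$ is regular and the quotient is a local ring of $B$. So $(B_2)_\qq$ is a complete intersection. Apply Lemma \ref{perturb} over $(1+\fa)^{-1}B_2$ to the Koszul complexes of $t$ and of $(t,g)$, in degrees $2,1,0$. We get an $N$, independent of $\tau'$, such that $H_1(t';B_2)$ and $H_1(t',g;B_2)$ vanish at all $\qq\supset\fa$. Hence $(B_2)_\qq/(t')$ is a complete intersection in which $g$ is a nonzerodivisor. These rings are the local rings of $B'\otimes_A\hat A$ at the primes over $\mm$. The claim follows by faithfully flat descent along $A\to\hat A$.

{\bf Return from the ultrapower.} The algebras $A_1$ and $B_1$ are finitely presented over $A$. Hence the compatible maps
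\[
\sigma\tau\colon A_1\to A^*,\qquad B_1\to B\subset V^*
\]
are represented, for almost all indices $u$, by compatible $A$-algebra maps $\tau_u\colon A_1\to A$ and $B_1\to V$. If $a\in A_1$ and $a'\in A$ satisfy $\tau(a)-a'\in\mm^N\hat A$, then $\sigma\tau(a)-a'\in\mm^NA^*$. Applying this to generators of $A_1$, we see that $\tau_u\equiv\tau$ modulo $\mm^N$ for almost all $u$.

Fix such an index and take $\tau'=\tau_u$. We get an $A$-algebra map $B'\to V$. It sends $Z_l$ to $y_l$ for $l\leq n$, because $b_lZ_l=a_l$. The center $\nn\subset B'$ of $V$ lies over $\mm$. By the claim, $B'_\nn$ is a complete intersection, and it embeds in $B'_\nn[1/\tau'(g)]$, which is a localization of $A$. So $B'_\nn\to V$ is injective. The image of $B'$ in $V$ is the required subalgebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
The image of $A$ in $R$ is a field, a Dedekind domain or an excellent Henselian local domain. It has $(*)$, in the last case by Proposition \ref{hensel}. Hence $R$ has $(*)$ by Lemma \ref{up}(1).
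\end{proof}

\end{document}
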